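\documentclass{amsbook}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lat}{\mathfrak{L}}
\newcommand{\Conf}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Pre}{\mathrm{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{Crystalline Equilibria of Particle Systems With Isotropic Long Range
Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in dimensions $d=2$ and $d=3$, a radial pair potential for which
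particles in $\R^d$ crystallize at positive temperature. It has a hard core, is
smooth beyond the core, and has an oscillating tail of size $o(r^{-(d+1)/2})$.
One and the same potential works for classical particles, bosons and fermions,
and in the quantum case the ground state is included. In particular, we obtain
periodic Gibbs measures which break the translation and rotation invariance of
the interaction. This answers the existence question for crystals in the class
of long--range potentials. The question for absolutely integrable tails remains
open. The proof uses a rotation invariant substitute for the space--averaging
functional of Bru and de Siqueira Pedra, together with a rigidity theorem which
turns sharp diffraction spheres into Bragg peaks.
\end{abstract}

\maketitle
\tableofcontents

\chapter*{Preface}

The translation invariant (t.i.) states of a gas of hard particles in $\R^d$
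form a compact convex set $E_1$, and each of them is an integral over ergodic
states. A solid is recognized in this decomposition: Its ergodic components are
averages of \emph{periodic} states whose density is concentrated near the sites
of a lattice.

Whether such states can result from forces which prefer no position and no
direction is the \emph{crystal problem} \cite{Simon,Radin,BlancLewin}. In its
weakest form it asks for one pair potential $v(|x-y|)$ in dimension $d\geq2$
whose equilibrium states at some temperature $T>0$ are crystalline. To our
knowledge, no example has been known, neither for classical nor for quantum
particles. The available theorems concern classical ground states,
one--dimensional systems, mean--field limits, or models in which a lattice or a
special particle shape is built in. They are discussed in Section
\ref{concluding}.

Our starting point is the treatment of long--range lattice models by Bru and de
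Siqueira Pedra \cite{BP}. They describe a mean--field interaction by the
\emph{space--averaging functional} $\Delta_A$ on t.i.\ states. This functional
is affine but discontinuous, and it is an infimum of continuous functionals. A
mean--field attraction rewards large values of $\Delta_A$ and thereby produces
long--range order. In spectral terms, $\Delta_A$ is the mass which a spectral
measure gives to one \emph{point}. A radial potential cannot see points of
Fourier space other than the origin, but it can see \emph{spheres}. We therefore
replace $\Delta_A$ by the mass $Q_\infty$ which the structure factor gives to
the spheres passing through the points of a dual lattice. This functional is
again affine and an infimum of continuous functionals $Q_R$, each of which is
the energy of a radial potential of range $R$.

Two difficulties remain. First, a mean--field attraction is not a pair
potential. We spread it over a rapidly increasing sequence of ranges $R_n$, with
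summable weights, and show that the order survives. This step is a form of an
idea of Israel \cite{Israel}. Second, a large value of $Q_\infty$ does not by
itself mean that there is a crystal: A Gaussian random wave has its spectrum on
a sphere and is mixing. We prove that a state which looks \emph{locally} like a
lattice, and which diffracts almost only on the spheres, is close to a single
lattice on \emph{all} scales. This rigidity theorem is the main new tool.

The text is organized as follows. Part \ref{partI} contains the framework
(Chapter \ref{framework}) and the main results, Theorems \ref{main} and
\ref{rigidity} (Chapter \ref{results}). Part \ref{partII} contains the proofs.
The potential is constructed in Chapter \ref{construction} and the rigidity
theorem is proven in Chapter \ref{bragg}. The standard results we use are stated
in Chapter \ref{appendix}.

\mainmatter
\part{Main Results and Discussions\label{partI}}

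\chapter{Particle Systems in the Continuum\label{framework}}

In Section \ref{states} we introduce states and crystals. Gibbs states are
defined in Section \ref{gibbs}, and the functional $Q_\infty$ in Section
\ref{shell}.

\begin{notation}[Conventions]
We fix $d\in\{2,3\}$. $B_R$ is the ball of radius $R$ centered at $0$, $\Av_B$
is the Lebesgue average over $B$, $\Lambda_l:=(-l,l)^d$, and
$\hat g(k):=\int g(x)\e^{-ik\cdot x}\dd x$. Constants $C$ may change from line
to line.
\end{notation}

\section{States and crystals\label{states}}

Let $\Conf$ be the set of all $\eta\subseteq\R^d$ whose points have mutual
distances at least $1$. We identify $\eta$ with its counting measure. In the
vague topology $\Conf$ is compact and metrizable. So is the set $E_1$ of t.i.\
probability measures on $\Conf$, in the weak$^*$--topology. We write $\nu(f)$
for expectations. Each $\nu\in E_1$ has a density $\rho(\nu)$ and a
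\emph{structure factor} $S_\nu$. The latter is the positive measure on $\R^d$
with
\begin{equation*}
\nu\big(|(g*\eta)(0)|^2\big)=\int|\hat g|^2\,\dd S_\nu
\end{equation*}
for all Schwartz functions $g$.

\begin{definition}[Reference lattice]\label{lattice}
$\Lat$ is the triangular lattice if $d=2$ and the face--centered cubic lattice
if $d=3$, with minimal distance $\sqrt2$. Its density is $\rho_*$. Its dual
lattice $\Lat^*:=\{G:G\cdot\Lat\subseteq2\pi\mathbb Z\}$ has the basis
$G_1,\dots,G_d$. The \emph{diffraction spheres} form the set
\begin{equation*}
K:=\{k\in\R^d:|k|\in\mathcal S\},\qquad
\mathcal S:=\{|G|:G\in\Lat^*\setminus\{0\}\}.
\end{equation*}
$\X\subseteq\Conf$ is the compact set of all congruent copies of $\Lat$. We fix
a continuous $\mathrm O(d)$--invariant function $\delta:\Conf\to[0,1]$ which
vanishes exactly on $\X$.
\end{definition}

Note that $|x|^2\in2\mathbb Z$ for all $x\in\Lat$.

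\begin{definition}[Crystals]\label{crystal}
A probability measure $\pi$ on $\Conf$ is an \emph{$\varepsilon$--crystal} if,
for some $O\in\mathrm O(d)$:
\begin{itemize}
\item[(i)] $\pi$ is invariant under the translations by $O\Lat$.
\item[(ii)] Each site of $O\Lat$ has a particle within distance $\varepsilon$
with probability at least $1-\varepsilon$.
\item[(iii)] The mean number of particles per unit cell is at most
$1+\varepsilon$.
\end{itemize}
A state of $E_1$ is \emph{$\varepsilon$--crystalline} if it is the average, over
a unit cell, of the translates of an $\varepsilon$--crystal.
\end{definition}

For small $\varepsilon$, an $\varepsilon$--crystal is neither translation nor
rotation invariant.

\section{Pressure and Gibbs states\label{gibbs}}

Let $V$ be an energy function on finite configurations. The hard core is always
imposed. The finite--volume pressure of classical particles is
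\begin{equation*}
p_l[V]:=\frac{T}{|\Lambda_l|}\ln\sum_{N\geq0}\frac1{N!}\int_{\Lambda_l^N}
\e^{-V(x_1,\dots,x_N)/T}\,\dd x .
\end{equation*}
For spinless bosons or fermions it is
\begin{equation*}
p_l[V]:=\frac{T}{|\Lambda_l|}\ln\sum_{N\geq0}
\operatorname{Trace}\,\e^{-(-\Delta+V)/T},
\end{equation*}
with Dirichlet conditions on the walls and on the hard core. In the quantum case
we also allow $T=0$. Then $-p_l[V]$ is the ground state energy per volume, and
``Gibbs state'' means any ground state.

By the Gibbs variational principle, $p_l[V]$ is convex in $T$ and is convex and
non--increasing in $V$. Moreover,
\begin{equation}\label{PB}
p_l[V]-p_l[V']\leq|\Lambda_l|^{-1}\langle V'-V\rangle_{l,V},
\end{equation}
where $\langle\cdot\rangle_{l,V}$ is the Gibbs state. Comparison with the ideal
gas shows that $p_l[0]$ is bounded, uniformly in $l$ and in bounded sets of
temperatures.

\begin{definition}[Limit Gibbs states]\label{limit}
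Take the law of the particle positions in $\langle\cdot\rangle_{l,V}$ and
average it over all translations by vectors of $\Lambda_l$. The set
$\mathit\Omega[V]\subseteq E_1$ consists of the limit points of these measures
as $l\to\infty$. For a pair potential $v$ and a chemical potential $\mu$ we
write $\mathit\Omega_{v,\mu}$ when $V=\sum_{i<i'}v(|x_i-x_{i'}|)-\mu N$.
\end{definition}

This set is non--empty, by compactness. No symmetry--breaking field or boundary
condition enters its definition.

\section{The shell--averaging functional $Q_\infty$\label{shell}}

Fix $J\in\mathbb N$. Choose a radial function
$\hat w_0\in C_c^\infty(\R^d\setminus\{0\})$ with $0\leq\hat w_0\leq1$ which
equals $1$ on $\{1/J\leq|k|\leq J\}$. Choose also an even function
$\phi\in C_c^\infty(\R)$, non--increasing on $[0,\infty)$, with $\phi(0)=1$. We
take its support so small that the functions $\phi(|k|-s)$, $s\in\mathcal S$,
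have disjoint supports within the support of $\hat w_0$.

\begin{definition}[Shell interactions]\label{QR}
For $R\geq1$ let
\begin{equation*}
\hat w_R(k):=\hat w_0(k)\sum_{s\in\mathcal S}\phi\big(R(|k|-s)\big).
\end{equation*}
For $R\in\{0\}\cup[1,\infty)$, finite $\eta\in\Conf$ and $\nu\in E_1$, let
\begin{equation*}
Q_R(\eta):=\sum_{x,y\in\eta}w_R(x-y),\qquad
Q_R(\nu):=\int\hat w_R\,\dd S_\nu,\qquad
Q_\infty(\nu):=\int_K\hat w_0\,\dd S_\nu .
\end{equation*}
\end{definition}

For finite $R$, $Q_R(\nu)$ is the mean of $\sum_yw_R(x-y)$ summed over the
particles $x$ in a unit volume. It is therefore continuous on $E_1$, and it is
the limit of $|\Lambda_l|^{-1}\langle Q_R\rangle_{l,V}$ along any sequence of
boxes defining a state of $\mathit\Omega[V]$. Since $\hat w_R$ decreases to
$\hat w_0\mathbf 1_K$,
\begin{equation}\label{inf}
Q_\infty(\nu)=\inf_RQ_R(\nu).
\end{equation}
This is the counterpart of the formula $\Delta_A(\rho)=\inf_L\rho(A_L^*A_L)$ of
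\cite{BP}. On states carried by $\X$, all the $Q_R$ take the same value
$q_*:=\rho_*^2\sum_{G\in\Lat^*}\hat w_0(G)$.

\begin{lemma}[Properties of the shell interactions]\label{Qlemma}
With constants independent of $R$:\newline
\emph{(i)} $Q_R(\eta)$ is non--increasing in $R$, and
$0\leq Q_R(\eta)\leq C|\eta|$.\newline
\emph{(ii)} If $\eta'\in\Conf$ is obtained from $\eta$ by deleting $N'$ points
and moving the others by at most $\sigma\leq1$, then
\begin{equation*}
|Q_R(\eta)-Q_R(\eta')|\leq C\big(\sigma|\eta|+\sqrt{N'|\eta|}\big).
\end{equation*}
\emph{(iii)} For $R\geq1$,
$|w_R(x)|\leq CR^{-1}(1+|x|)^{-(d-1)/2}(1+|x|/R)^{-2}$.
\end{lemma}

\chapter{Crystalline Equilibrium States\label{results}}

Section \ref{existence} states the existence of crystals, and Section
\ref{rigid} the geometric result behind it. Earlier work and the limits of the
method are discussed in Section \ref{concluding}.

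\section{Existence of crystals\label{existence}}

\begin{theorem}[Crystallization at positive temperature]\label{main}
Let $d\in\{2,3\}$, $T_0>0$ and $\varepsilon>0$. There are a radial pair
potential $v$ and a number $\mu_0$ with the following properties.\newline
\emph{(i)} $v=+\infty$ on $[0,1]$, $v$ is smooth on $(1,\infty)$, $v$ is stable,
and
\begin{equation*}
v(r)=o\big(r^{-(d+1)/2}\big)\qquad\text{as }r\to\infty .
\end{equation*}
It is the sum of a non--negative potential of finite range and a function whose
Fourier transform is continuous and compactly supported.\newline
\emph{(ii)} Let $|\mu-\mu_0|\leq1$. Consider classical particles at
$0<T\leq T_0$, or bosons or fermions at $0\leq T\leq T_0$. Then the pressure has
a thermodynamic limit. For every $\nu\in\mathit\Omega_{v,\mu}$, ergodic
components of $\nu$ of total weight at least $1-\varepsilon$ are
$\varepsilon$--crystalline.\newline
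\emph{(iii)} In the classical case, the $\varepsilon$--crystals in \emph{(ii)}
are Gibbs measures of $v$, in the sense of Equation \eqref{GNZ} below.
\end{theorem}

The theorem holds for whole intervals of temperatures and chemical potentials.
In the quantum case it is a statement on the joint distribution of the particle
positions.

\section{Rigidity of sharp diffraction spheres\label{rigid}}

The next theorem involves no Hamiltonian.

\begin{theorem}[From diffraction spheres to Bragg peaks]\label{rigidity}
For every $\varepsilon>0$ there is $J\in\mathbb N$ with the following property.
If $\nu\in E_1$ satisfies
\begin{equation}\label{hyp}
\nu(\delta)\leq1/J\qquad\text{and}\qquad
S_\nu\big(\{1/J\leq|k|\leq J\}\setminus K\big)\leq1/J,
\end{equation}
then ergodic components of $\nu$ of total weight at least $1-\varepsilon$ are
$\varepsilon$--crystalline.
\end{theorem}

The first condition in \eqref{hyp} is local, and it also holds for a polycrystal
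with large grains. Such a state fails the second condition, because finite
grains broaden the diffraction spheres. Both conditions are rotation invariant,
so that they can be enforced by radial potentials.

\section{Concluding Remarks\label{concluding}}

\subsection{Comparison with previous results}

For classical ground states, crystallization is known for certain radial
potentials in the plane \cite{Theil}, for potentials with compactly supported
Fourier transform \cite{Suto}, and in three dimensions with an additional
three--body term \cite{FlatleyTheil}. At positive temperature, periodic states
are known for Coulomb systems which are one--dimensional \cite{Kunz,JansenJung}
or quasi--one--dimensional \cite{AJJ}. In higher dimensions, order has been
proven for models formulated on a reference lattice \cite{HMR,GiulianiTheil},
and a fluid--solid transition for hard particles of a special non--spherical
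shape \cite{BLRW}. Non--uniform densities also appear in the Kac limit
\cite{GatesPenrose,GreweKlein}, in which the range of the potential is sent to
infinity. Theorem \ref{main} concerns a fixed radial potential. In the plane it
does not contradict the absence of positional order proven in
\cite{FrohlichPfister,Richthammer}, which requires faster decay.

\subsection{Origin of the method}

From \cite{BP} we take the description of a mean--field attraction by an upper
semi--continuous affine functional of the type \eqref{inf}, and its use to force
long--range order in the ergodic components. The limit $R\to\infty$ is a Kac
limit, as in \cite{LP,Lieb}. That convexity can force order with a summable
series of attractions is due to Israel \cite{Israel}, who used the
Bishop--Phelps theorem. See also \cite{vanEnter} for the breaking of periodicity
on lattices. Proposition \ref{iteration} is a version of this idea which only
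refers to pressures. In Chapter \ref{bragg}, the localization of oscillations in
frequency cones is the principle of compensated compactness
\cite{Tartar,Gerard}, and \eqref{WW} is a form of the uniform Wiener--Wintner
theorem \cite{Bourgain}.

\subsection{What is not proven}

The tail of $v$ is square integrable. In three dimensions it is $o(r^{-2})$. We
do \emph{not} obtain absolute integrability: A shell of width $1/R$ corresponds
to a potential of size $R^{-(d+1)/2}$ at distance $R$, and our argument gives no
control on the growth of the ranges $R_n$. Crystallization at $T>0$ for tempered
potentials, such as hard spheres or the Lennard--Jones potential, thus remains
open. We also make no statement on the ergodic components of total weight at
most $\varepsilon$ which are left out in Theorem \ref{main}.

\part{Proofs and Complementary Results\label{partII}}

\chapter{Construction of the Interaction\label{construction}}

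In this chapter we deduce Theorem \ref{main} from Theorem \ref{rigidity}. A
potential of finite range enforces the first condition of \eqref{hyp} (Section
\ref{short}), and a series of shell interactions enforces the second (Section
\ref{series}).

\section{Estimates on the shell interactions}

\begin{proof}[Proof of Lemma \ref{Qlemma}]
For a finite signed measure $\xi$ one has
$Q_R(\xi)=(2\pi)^{-d}\int\hat w_R|\hat\xi|^2$. So $\sqrt{Q_R}$ is a semi--norm
which decreases with $R$. Let $\psi$ be a Schwartz function with $\hat\psi=1$ on
the support of $\hat w_0$. Then $Q_R(\xi)\leq\|\psi*\xi\|_2^2$. By the hard
core, $\|g*\eta\|_2^2\leq C_g|\eta|$ for every bounded, rapidly decreasing $g$.
This gives (i). Moving points by at most $\sigma$ changes $\psi*\eta$ pointwise
by at most $\sigma g*\eta$, where $g(x):=\sup_{x+B_1}|\nabla\psi|$. Deleting
$N'$ points changes it by at most $C\sqrt{N'}$ in $L^2$. This gives (ii).

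For (iii), the case $|x|\leq1$ follows from $\|\hat w_R\|_1\leq C/R$. For
$|x|\geq1$ use polar coordinates. The Fourier transform of the unit sphere has
the form $\sum_\pm\e^{\pm it}b_\pm(t)$, with
$|b_\pm^{(n)}(t)|\leq C_nt^{-(d-1)/2-n}$ for $t$ bounded away from $0$. The
radial integral runs over a set of length at most $C/R$, which gives the bound
without its last factor. Two integrations by parts multiply this bound by
$C(R/|x|)^2$.
\end{proof}

\section{The short--range part\label{short}}

Let $\Phi_0$ be infinite on $[0,1]$. On $(1,\infty)$ we take it smooth and
non--increasing, diverging at $1$, and zero on $[6/5,\infty)$. Let $\vartheta$
be a smooth non--increasing function, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. For $j\in\mathbb N$ define
\begin{equation*}
\Phi_j(r):=\Phi_0(r)+j\,\vartheta(r/j)\sin^2(\pi r^2/2)
\end{equation*}
and, for $\nu\in E_1$,
\begin{equation*}
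e_j(\nu):=\nu\Big(\frac12\sum_{x\in\eta\cap[0,1)^d}\
\sum_{y\in\eta\setminus\{x\}}\Phi_j(|x-y|)\Big)+\rho_*-\rho(\nu).
\end{equation*}
The functional $e_j$ is lower semi--continuous, is non--decreasing in $j$, and
vanishes on states carried by $\X$. Let $\gamma_j:=-\inf e_j(E_1)\geq0$.

\begin{lemma}[Local crystallization]\label{local}
\emph{(i)} $\gamma_j\to0$ as $j\to\infty$.\newline
\emph{(ii)} For each $\tau>0$ there are $j_0$ and $\tau'>0$ such that
$j\geq j_0$ and $e_j(\nu)\leq\tau'$ imply $\nu(\delta)\leq\tau$ and
$Q_0(\nu)\leq q_*+\tau$.
\end{lemma}

\begin{proof}
Let $j_n\to\infty$, $\limsup e_{j_n}(\nu_n)\leq0$ and $\nu_n\to\nu$. Then
$e_j(\nu)\leq0$ for all $j$. Hence $\rho(\nu)\geq\rho_*$, and almost surely all
squared distances in $\eta$ are even integers.

Take such a non--empty $\eta$ and $x_0\in\eta$. By polarization, the vectors
$x-x_0$, $x\in\eta$, have integer scalar products. All elements of the group
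they generate thus have even squared length. So $\eta$ is contained in a
translate $\zeta$ of a discrete group with minimal distance at least $\sqrt2$,
and $\zeta$ depends covariantly on $\eta$. By Theorem \ref{gauss}, $\zeta$ has
density at most $\rho_*$, with equality only if $\zeta\in\X$. As
$\rho(\nu)\geq\rho_*$, we get $\zeta\in\X$ almost surely, and the t.i.\ point
process $\zeta\setminus\eta$ has density zero. It is therefore empty, and
$\nu(\X)=1$.

Consequently $\nu_n(\delta)\to0$, $Q_0(\nu_n)\to q_*$, and
$e_{j_n}(\nu_n)\geq\rho_*-\rho(\nu_n)\to0$. Both assertions now follow from the
compactness of $E_1$.
\end{proof}

\section{Estimates on the pressure}

For $\kappa\geq1$ and $|\mu'-\kappa|\leq1$ let
\begin{equation*}
V_0(\eta):=\kappa\sum_{\{x,y\}\subseteq\eta}\Phi_j(|x-y|)-\mu'|\eta| .
\end{equation*}
If $W$ is a finite combination of the $Q_R$, $R\geq1$, with non--negative
coefficients, we set
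\begin{equation*}
\Pre(W):=\lim_{l\to\infty}p_l[V_0-W],\qquad
\Pi(W,t):=\lim_{R\to\infty}\Pre(W+tQ_R),\quad t\geq0 .
\end{equation*}
The first limit exists by Theorem \ref{ruelle}. (For $T=0$ see the proof of
Lemma \ref{uniform}.) The second is a decreasing limit, by Lemma \ref{Qlemma}
(i). Thus $\Pi(W,t)$ is convex in $t$, and $\Pi(W,0)=\Pre(W)$. It is the
pressure in the presence of a mean--field attraction of strength $t$.

\begin{notation}[Parameters]
``For all parameters'' means for the three types of particles, all temperatures
of Theorem \ref{main} (ii), and all $\mu'$ with $|\mu'-\kappa|\leq1$.
\end{notation}

\begin{lemma}[A priori bounds]\label{apriori}
For all parameters, $t\geq0$ and $0<\sigma<1/10$,
\begin{align*}
\Pre(0)&\leq\kappa(\rho_*+\gamma_j)+C,\\
\Pi(0,t)&\geq\kappa(\rho_*-C_j\sigma)+t(q_*-C\sigma)-C_\sigma .
\end{align*}
No constant depends on $\kappa$ or $t$, and only $C_j$ depends on $j$.
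\end{lemma}

\begin{proof}
Space averages of any sequence of configurations in the boxes $\Lambda_l$ have
their limit points in $E_1$. By lower semi--continuity of $e_j$, it follows that
$V_0\geq-(\kappa(\rho_*+\gamma_j)+C+o(1))|\Lambda_l|$ uniformly on $\Lambda_l$.
The first bound follows, since $p_l[0]\leq C$.

For the second bound, use a trial state with one particle in each ball of radius
$\sigma$ around the sites of $\Lat\cap\Lambda_{l-1}$. Classically the particles
are independent and uniformly distributed. In the quantum case, take the
(anti)symmetrized product of smooth wave functions supported in the balls. The
entropic or kinetic cost is at most $C_\sigma|\Lambda_l|$. On the support of
this state,
\begin{equation*}
\sum_{\{x,y\}}\Phi_j(|x-y|)\leq C_j\sigma|\Lambda_l|\qquad\text{and}\qquad
Q_R\geq(q_*-C\sigma-o(1))|\Lambda_l|,
\end{equation*}
by Lemma \ref{Qlemma} (ii). Let $l\to\infty$ and then $R\to\infty$.
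\end{proof}

\begin{lemma}[Uniformity of the Kac limit]\label{uniform}
Fix $j$, $\kappa$, $W$ and $t$. Then $\Pre(W+tQ_R)$ converges to $\Pi(W,t)$
uniformly for all parameters.
\end{lemma}

\begin{proof}
It suffices to show that the functions $(T,\mu')\mapsto\Pre(W+tQ_R)$ are
uniformly equicontinuous. They are uniformly Lipschitz in $\mu'$, by the hard
core. They are also convex in $T$ and uniformly bounded for $T\leq T_0+1$.

In the quantum case, $p_l$ is moreover non--decreasing in $T$. It is then
Lipschitz on $[0,T_0]$, uniformly in $R$ and $l$. This also gives the existence
of the thermodynamic limit at $T=0$.

In the classical case only the limit $T\to0$ needs attention. Let
$V:=V_0-W-tQ_R$ and $g_l:=-|\Lambda_l|^{-1}\inf V$. Clearly $p_l[V]\leq g_l+T$.
Take $\eta\subseteq\Lambda_l$ with $V(\eta)\leq\inf V+1\leq1$. Its
$\Phi_j$--energy is at most $C|\Lambda_l|$. For small $s>0$, at most
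$C|\Lambda_l|/\Phi_0(1+s)$ of its points thus have a neighbor closer than $1+s$.
Delete these points, and those within distance $1$ of the walls. Let each
remaining point move in a ball of radius $\sigma\leq s/4$. Since $\Phi_j\geq0$,
Lemma \ref{Qlemma} (ii) yields
\begin{equation*}
p_l[V]\geq g_l-C\Phi_0(1+s)^{-1/2}-C_s\sigma-CT|\ln\sigma|-o(1)
\end{equation*}
as $l\to\infty$. Choosing first $s$, then $\sigma$, then $T$, we see that
$\limsup_l|p_l[V]-g_l|$ tends to $0$ with $T$, uniformly in $R$ and $\mu'$. As
$g_l$ does not depend on $T$, the equicontinuity follows.
\end{proof}

\section{From a mean--field attraction to a pair potential\label{series}}

\begin{proposition}[Persistence of the order]\label{iteration}
Assume that $\epsilon_0>0$ and that, for all parameters and all $t\geq0$,
\begin{equation*}
\Pi(0,t)-\Pre(0)\geq m_0t-\epsilon_0 .
\end{equation*}
Let $\lambda>0$ and $\lambda_n:=2^{-n}\lambda$. Then there is an increasing
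sequence $R_n\to\infty$ such that, with $W:=\sum_{n\geq1}\lambda_nQ_{R_n}$ and
for all parameters, $p_l[V_0-W]$ converges and
\begin{equation*}
Q_\infty(\nu)\geq m_0-4\epsilon_0/\lambda\qquad
\text{for all }\nu\in\mathit\Omega[V_0-W].
\end{equation*}
\end{proposition}

\begin{proof}
Let $\epsilon_n:=4^{-n}\epsilon_0$, $m_n:=m_{n-1}-\epsilon_{n-1}/\lambda_n$ and
$W_0:=0$. Then $m_n$ decreases to $m_0-4\epsilon_0/\lambda$. By Lemma
\ref{uniform}, we can choose inductively $R_n\geq R_{n-1}+1$, with $R_0:=0$,
such that $W_n:=W_{n-1}+\lambda_nQ_{R_n}$ satisfies
\begin{equation}\label{choice}
\Pre(W_n)\leq\Pi(W_{n-1},\lambda_n)+\epsilon_n
\end{equation}
for all parameters. We claim that
\begin{equation}\label{slope}
\Pi(W_n,t)-\Pre(W_n)\geq m_nt-\epsilon_n,\qquad t\geq0 .
\end{equation}
For $n=0$ this is the assumption. Suppose it holds for $n-1$. Since
$Q_{R_n}\geq Q_R$ for $R\geq R_n$, and by convexity,
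\begin{align*}
\Pi(W_n,t)&\geq\Pi(W_{n-1},\lambda_n+t)\\
&\geq\Pi(W_{n-1},\lambda_n)
+t\,\frac{\Pi(W_{n-1},\lambda_n)-\Pre(W_{n-1})}{\lambda_n}.
\end{align*}
The quotient is at least $m_n$. Together with \eqref{choice}, this proves
\eqref{slope}.

By Lemma \ref{Qlemma} (i),
$0\leq W-W_n\leq\lambda_nQ_{R_{n+1}}\leq C\lambda_n|\Lambda_l|$. Hence
$p_l[V_0-W]$ converges to a limit $\Pre(W)$. For $N>n$ one has
$W\geq W_n+(\lambda_n-\lambda_N)Q_{R_N}$, and so
$\Pre(W)\geq\Pi(W_n,\lambda_n-\lambda_N)$. Using \eqref{slope} and letting
$N\to\infty$,
\begin{equation*}
\Pre(W)-\Pre(W_n)\geq m_n\lambda_n-\epsilon_n .
\end{equation*}
By \eqref{PB}, the left--hand side is at most $\lambda_nQ_{R_{n+1}}(\nu)$ for
every $\nu\in\mathit\Omega[V_0-W]$. Divide by $\lambda_n$, let $n\to\infty$, and
use \eqref{inf}.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of \emph{(i)} and \emph{(ii)}]
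Take $J$ from Theorem \ref{rigidity} and define the $Q_R$ with this $J$. Put
$\tau:=1/(2J)$ and take $j_0,\tau'$ from Lemma \ref{local}. By Lemma
\ref{apriori}, Proposition \ref{iteration} applies with
\begin{equation*}
m_0=q_*-C\sigma,\qquad\epsilon_0=\kappa(\gamma_j+C_j\sigma)+C_\sigma .
\end{equation*}
We use it with $\lambda=b\kappa$, where $b>0$. Every
$\nu\in\mathit\Omega[V_0-W]$ then satisfies
\begin{equation}\label{first}
Q_\infty(\nu)\geq q_*-C\sigma-\frac4b\Big(\gamma_j+C_j\sigma
+\frac{C_\sigma}{\kappa}\Big).
\end{equation}
Next, \eqref{PB} with $V'=0$ and the inequality $W\geq0$ give
\begin{equation*}
|\Lambda_l|^{-1}\langle V_0-W\rangle_{l,V_0-W}\leq p_l[0]-p_l[V_0].
\end{equation*}
We insert $W\leq Cb\kappa|\Lambda_l|$ and the second bound of Lemma
\ref{apriori} for $t=0$. By lower semi--continuity,
\begin{equation}\label{second}
e_j(\nu)\leq Cb+C_j\sigma+C_\sigma/\kappa .
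\end{equation}
Choose first $b$ small, then $j\geq j_0$ large, then $\sigma$ small, and finally
$\kappa$ large. In this way \eqref{first} and \eqref{second} give
$Q_\infty(\nu)\geq q_*-\tau$ and $e_j(\nu)\leq\tau'$. By Lemma \ref{local},
$\nu(\delta)\leq1/J$ and $Q_0(\nu)-Q_\infty(\nu)\leq2\tau=1/J$. So \eqref{hyp}
holds and Theorem \ref{rigidity} applies.

Finally, $V_0-W$ is the energy of the radial pair potential
\begin{equation}\label{v}
v:=\kappa\Phi_j-2\sum_{n\geq1}\lambda_nw_{R_n}
\end{equation}
at the chemical potential $\mu=\mu'+\sum_n\lambda_nw_{R_n}(0)$. This defines
$\mu_0$ and proves (ii). Stability follows from Lemma \ref{Qlemma} (i). The
series $\sum\lambda_n\hat w_{R_n}$ converges uniformly and has compact support,
so the second term of \eqref{v} is smooth. By Lemma \ref{Qlemma} (iii),
$|x|^{(d+1)/2}|w_{R_n}(x)|$ is bounded uniformly in $n$ and $x$, and it tends to
zero as $|x|\to\infty$ for each $n$. Dominated convergence gives the decay in
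(i).
\end{proof}

For (iii), let $h_n(x,\eta)$ be the energy of a particle at $x$ in the
configuration $\eta$ when the series \eqref{v} is cut after $n$ terms. A
\emph{Gibbs measure} of $v$ is a probability measure $\pi$ on $\Conf$ for which
$h:=\lim h_n$ exists almost surely and the Georgii--Nguyen--Zessin equation
\cite{NZ} holds: For all measurable $F\geq0$,
\begin{equation}\label{GNZ}
\pi\Big(\sum_{x\in\eta}F(x,\eta\setminus\{x\})\Big)
=\int\pi\Big(F(x,\eta)\,\e^{(\mu-h(x,\eta))/T}\Big)\dd x .
\end{equation}

\begin{proof}[Proof of \emph{(iii)}]
With $\psi$ as in the proof of Lemma \ref{Qlemma}, one has
$w_R*\eta=\psi*w_R*\eta$ and $\|w_R*\eta\|_2^2\leq C|\eta|$. So, for each ball
$B$, the mean of $\sup_B|w_R*\eta|^2$ is bounded uniformly in $R$, both in the
space--averaged Gibbs states and in their limits $\nu$. Therefore $h_n$
converges almost surely, locally uniformly, and the mean of $\sup_B|h-h_n|$ is
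at most $C_B\lambda_n$ in all these states.

The finite--volume Gibbs measures satisfy \eqref{GNZ} for $x\in\Lambda_l$. Apply
this to $F/(1+\e^{(\mu-h)/T})$, where $F$ is continuous and compactly supported
in $x$. Then $h$ enters both sides through bounded Lipschitz functions.
Replacing $h$ by $h_n$ causes an error $\mathcal O(\lambda_n)$ and makes both
integrands continuous on $\Conf$. Letting $l\to\infty$ and then $n\to\infty$, we
obtain the same identity for $\nu$. It extends to all measurable $F\geq0$, and
this gives \eqref{GNZ} for $\nu$.

The ergodic component of $\eta$, and the position $c(\eta)$ defined in Section
\ref{proofrigid}, are determined by limits of space averages. They do not change
when a point is added or removed. Multiplying $F$ by functions of these
variables shows that the conditional measures satisfy \eqref{GNZ}. These
measures are the translates of the crystals.
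\end{proof}

\chapter{From Diffraction Spheres to Bragg Peaks\label{bragg}}

This chapter proves Theorem \ref{rigidity}. Its core is a deterministic
statement, Proposition \ref{coherence}, which is obtained by induction on the
scale. The induction step is a blow--up argument, given in Section
\ref{blowup}. We return to states in Section \ref{proofrigid}.

\section{Coherence on all scales}

For $\eta\in\Conf$ and $k\in\R^d$ let
\begin{equation*}
a_R(\eta,k):=\frac1{\rho_*|B_R|}\sum_{y\in\eta\cap B_R}\e^{-ik\cdot y},\qquad
I_R(\eta):=\max_{O\in\mathrm O(d)}\ \min_{1\leq i\leq d}|a_R(\eta,OG_i)| .
\end{equation*}
Let $\mathcal Mf:=\sup_{R\geq1}\Av_{B_R}f$. For each $s\in\mathcal S$ fix a
radial $\hat\varphi_s\in C_c^\infty(\R^d\setminus\{0\})$ with
$0\leq\hat\varphi_s\leq1$. We require that it equals $1$ near the sphere of
radius $s$ and that its support meets no other sphere of $K$.

\begin{definition}[Regular sequences]\label{regular}
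A sequence $\{\eta_j\}\subseteq\Conf$ is \emph{regular} if
$\mathcal M\big(x\mapsto\delta(\eta_j-x)\big)\to0$ and if, for each
$s\in\mathcal S$ and all large $j$,
\begin{equation*}
\varphi_s*\eta_j=u_{s,j}+r_{s,j},\qquad(\Delta+s^2)u_{s,j}=0,\qquad
\mathcal M|r_{s,j}|^2\to0 .
\end{equation*}
\end{definition}

\begin{proposition}[Coherence on all scales]\label{coherence}
Let $\{\eta_j\}$ be regular and $0<\varepsilon\leq10^{-9}$. For all large $j$,
one has $I_R(\eta_j)\geq1-\varepsilon$ for all sufficiently large $R$ of the
form $2^n$.
\end{proposition}

\begin{lemma}[Doubling of the scale]\label{doubling}
Let $\{\eta_j\}$ be regular, $R_j\to\infty$ and
$I_{R_j}(\eta_j)\geq1-10^{-9}$. Then $I_{2R_j}(\eta_j)\to1$ along a subsequence.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{coherence}]
All limit points of $\{\eta_j\}$ lie in $\X$. Hence
$\liminf_jI_R(\eta_j)\geq1-C/R$ for each fixed $R$. Choose a power of two $R_0$
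with $C/R_0<\varepsilon$. Suppose that, for infinitely many $j$, there is a
power of two $R\geq R_0$ with $I_R(\eta_j)<1-\varepsilon$, and call the smallest
one $2R_j$. Then $R_j\to\infty$ and $I_{R_j}(\eta_j)\geq1-\varepsilon$ for large
$j$. This contradicts Lemma \ref{doubling}.
\end{proof}

\section{Proof of Lemma \ref{doubling}\label{blowup}}

Regularity is preserved by orthogonal maps. So we may assume that
\begin{equation}\label{start}
|a_{R_j}(\eta_j,G_i)|\geq1-10^{-9},\qquad i=1,\dots,d .
\end{equation}
Let $\mathbb T:=\R^d/\Lat$. By Theorem \ref{young}, along a subsequence, the
maps
\begin{equation*}
X\mapsto(\eta_j-R_jX,\ R_jX\bmod\Lat)\in\Conf\times\mathbb T
\end{equation*}
generate a Young measure $\{\mathbb P_X\}_{X\in\R^d}$. By regularity,
$\mathbb P_X$ is carried by $\X\times\mathbb T$ for almost every (a.e.) $X$. We
denote its expectation and variance by $\mathbb E_X$ and $\Var_X$.

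Fix a radial Schwartz function $\chi$ with $0\leq\hat\chi\leq1=\hat\chi(0)$ and
$\hat\chi$ supported in $B_1$. Put $\chi_L:=L^{-d}\chi(\cdot/L)$ and define the
local amplitudes
\begin{equation*}
A_k^L(\eta;x):=\rho_*^{-1}\sum_{y\in\eta}\chi_L(x-y)\,\e^{-ik\cdot y}.
\end{equation*}
For $G\in\Lat^*$, the amplitude $A_G^L(\eta;x)$ is a continuous function of
$(\eta-x,x\bmod\Lat)$, which we denote by $A_G^L$ as well. At a point
$(c+O\Lat,z)$ of $\X\times\mathbb T$, Poisson summation shows that
$|A_G^L|\leq1$ for large $L$ and that
\begin{equation*}
A_G:=\lim_{L\to\infty}A_G^L
=\e^{-iG\cdot(z+c)}\,\mathbf 1[G\in O\Lat^*].
\end{equation*}
Thus $G\mapsto A_G$ is a character of a subgroup of $\Lat^*$, extended by zero.
We call the outcome \emph{aligned} if this subgroup is $\Lat^*$. Checking the
cases $A_H\neq0$ and $A_H=0$, one finds
\begin{equation}\label{char}
|A_{G+H}-A_G|\leq|1-A_H|,\qquad G,H\in\Lat^* .
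\end{equation}

Let $\bar A_G(X):=\mathbb E_XA_G$. The weak limit of $A_G^L(\eta_j;R_jX)$ is
$\mathbb E_XA_G^L$. Since $\int\chi_L=1$, it is also the density of the vague
limit of the rescaled point measures below, and so it does not depend on $L$.
Hence $\mathbb E_XA_G^L=\bar A_G(X)$ and
\begin{equation}\label{vague}
\frac1{\rho_*R_j^d}\sum_{y\in\eta_j}\e^{-iG\cdot y}\,\delta_{y/R_j}
\longrightarrow\bar A_G(X)\,\dd X ,
\end{equation}
where $\delta_{y/R_j}$ is a Dirac mass. By the hard core, \eqref{vague} can be
tested against continuous functions restricted to balls.

A \emph{box of side $n$} is a translate, by an element of $\Lat^*$, of
$F_n:=\{\sum_ih_iG_i:h_i\in\{0,\dots,n-1\}\}$.

\begin{lemma}[Transport and suppression of fluctuations]\label{transport}
\emph{(i)} For each $G\in\Lat^*$, $\bar A_G$ is invariant under translations in
the direction $G$.\newline
\emph{(ii)} For a.e.\ $X$, all boxes $F$ of side $n$ and all $|c_G|\leq1$,
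\begin{equation*}
\Var_X\Big(\frac1{|F|}\sum_{G\in F}c_GA_G\Big)\leq\frac1n .
\end{equation*}
\end{lemma}

\begin{proof}
Let $G\neq0$, $s:=|G|$, and let $L$ be so large that $\hat\varphi_s=1$ on
$G+B_{1/L}$. Then $A_G^L(\eta_j;\cdot)=U_j+r_j$, where
\begin{equation*}
U_j:=\rho_*^{-1}\chi_L*(\e^{-iG\cdot}u_{s,j}),\qquad
r_j:=\rho_*^{-1}\chi_L*(\e^{-iG\cdot}r_{s,j}).
\end{equation*}
By regularity, $\theta\,r_j(R_j\cdot)\to0$ in $L^2$ for every Schwartz function
$\theta$. Moreover, $(\Delta+2iG\cdot\nabla)U_j=0$, so that $U_j(R_j\cdot)$ is
annihilated by $R_j^{-1}\Delta+2iG\cdot\nabla$. Its weak limit $\bar A_G$ thus
satisfies $G\cdot\nabla\bar A_G=0$. This is (i).

For (ii), let $\theta$ be a Schwartz function with compactly supported Fourier
transform, and
\begin{equation*}
Z_G^j:=\theta\cdot\big(A_G^L(\eta_j;R_j\cdot)-\bar A_G\big),\qquad
D_G:=\{\xi\in\R^d:|G\cdot\xi|\leq|\xi|/L\}.
\end{equation*}
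We claim that the $L^2$--norm of $\hat Z_G^j$ outside the cone $D_G$ tends to
$0$. For $G=0$ there is nothing to prove. For $G\neq0$, the Fourier support of
$U_j$ lies in the set of $q$ with $|q|\leq1/L$ and $2G\cdot q=-|q|^2$. On this
set $|G\cdot q|\leq|q|/(2L)$, and this inequality is invariant under scaling. So
there is $M_0$, independent of $j$, such that the Fourier transform of
$\theta\,U_j(R_j\cdot)$ is supported in $B_{M_0}\cup D_G$. For $M\geq M_0$, the
norm in question is therefore at most
\begin{equation*}
\|\mathbf 1_{B_M}\hat Z_G^j\|_2
+\|\mathbf 1_{B_M^c}\widehat{\theta\bar A_G}\|_2
+C\|\theta\,r_j(R_j\cdot)\|_2 .
\end{equation*}
The first term tends to $0$, because $\hat Z_G^j$ is bounded and converges
pointwise to $0$. The last term also tends to $0$. The middle term does not
depend on $j$ and vanishes as $M\to\infty$. This proves the claim.

Fix $F$. For large $L$, the cones of $d$ linearly independent vectors of $F$
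meet only at $0$. For $\xi\neq0$, the vectors $G\in F$ with $\xi\in D_G$ then
lie in a hyperplane, which contains at most $|F|/n$ points of $F$. By the
Cauchy--Schwarz inequality in Fourier space,
\begin{equation*}
\Big\|\sum_{G\in F}c_GZ_G^j\Big\|_2^2\leq\frac{|F|}{n}\sum_{G\in F}
\|Z_G^j\|_2^2+o(1).
\end{equation*}
In the limit $j\to\infty$ this gives
\begin{equation*}
\int|\theta|^2\Var_X\Big(\sum_{G\in F}c_GA_G^L\Big)\dd X
\leq\frac{|F|^2}{n}\int|\theta|^2\,\dd X .
\end{equation*}
Such functions $\theta$ are dense in $L^2$, so the inequality holds for a.e.\
$X$. Let $L\to\infty$. Using countably many boxes and a countable dense set of
coefficients, we obtain (ii).
\end{proof}

We call $X$ \emph{pure} if $|\bar A_G(X)|=1$ for all $G\in\Lat^*$. At such a
point each $A_G$ is almost surely constant, and $G\mapsto\bar A_G(X)$ is a
character. For $X$ to be pure, it suffices that $|\bar A_G(X)|=1$ for the
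vectors $G$ of one basis.

\begin{lemma}[Almost pure points are pure]\label{pure}
The set of pure points has positive measure.
\end{lemma}

\begin{proof}
By \eqref{start} and \eqref{vague}, the set of $X\in B_1$ with
$\sum_i(1-|\bar A_{G_i}(X)|)\leq10^{-8}$ has positive measure. Fix such an $X$
at which Lemma \ref{transport} (ii) holds, and let $\|\cdot\|$ be the norm of
$L^2(\mathbb P_X)$. Multiplying $A_G$ by a fixed character of $\Lat^*$ affects
neither \eqref{char} nor Lemma \ref{transport} (ii). So we may assume that
$\bar A_{G_i}(X)\geq0$ for all $i$. Then $\|1-A_{G_i}\|^2\leq2\cdot10^{-8}$, and
the outcome is aligned with probability at least $1-10^{-7}$.

Take $n=100$. By \eqref{char}, $\|A_{G+H}-A_G\|\leq1/10$ for all $G\in\Lat^*$
and $H\in F_n$. Thus $A_G$ is within $1/10$ of its average over the box $G+F_n$,
and this average has standard deviation at most $1/10$. It follows that
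$\Var_XA_G\leq1/25$, and hence that
\begin{equation*}
\big|\mathbb E_X\big(A_G\mathbf 1[\text{aligned}]\big)\big|\geq0.97
\qquad\text{for \emph{all} }G\in\Lat^* .
\end{equation*}
These expectations are the Fourier coefficients of a positive measure on
$\mathbb T$ of mass at most $1$. By Theorem \ref{wiener}, it has an atom of mass
at least $0.9$. After multiplication by another character, we may thus assume
that, with probability at least $0.9$, $A_G=1$ for all $G$.

Now let $n$ be arbitrary and $Y_n:=|F_n|^{-1}\sum_{G\in F_n}A_G$. Since $Y_n=1$
with probability at least $0.9$,
\begin{equation*}
0.9\,|1-\mathbb E_XY_n|^2\leq\Var_XY_n\leq1/n .
\end{equation*}
As $|A_G|\leq1$, the average of $\|1-A_G\|^2$ over $F_n$ therefore tends to $0$.
By \eqref{char}, $\|1-A_H\|\leq\|1-A_G\|+\|1-A_{G+H}\|$. Averaging over
$G\in F_n$ and letting $n\to\infty$, we get $A_H=1$ almost surely, for every
$H$. So $X$ is pure.
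\end{proof}

\begin{lemma}[The limit is one crystal]\label{affine}
There are an antisymmetric matrix $M$ and numbers $c_G$ of modulus one such that
$\bar A_G(X)=c_G\,\e^{-iMG\cdot X}$ for all $G\in\Lat^*$ and a.e.\ $X\in\R^d$.
\end{lemma}

\begin{proof}
Let $P$ be the set of pure points, $t\in\R$ and $m\in\mathbb N$. The vectors
$G_1,G_2+mG_1,\dots,G_d+mG_1$ form a basis of $\Lat^*$. By Lemma
\ref{transport} (i), for a.e.\ $X$,
\begin{equation*}
\mathbf 1_P(X)\geq\mathbf 1_P(X+tG_1)\prod_{i=2}^d
\mathbf 1_P\big(X+t(G_1+G_i/m)\big).
\end{equation*}
Translations are continuous in $L^1_{\mathrm{loc}}$. Letting $m\to\infty$ we get
$\mathbf 1_P(X)\geq\mathbf 1_P(X+tG_1)$ a.e., for every $t$. The same holds for
$G_2,\dots,G_d$. So $\mathbf 1_P$ is a.e.\ constant and, by Lemma \ref{pure},
a.e.\ point is pure.

Fix $H\in\Lat^*$ and put $f:=\bar A_H$. Write $\nabla_hf:=f(\cdot+h)/f$. For any
$G\in\Lat^*$ one has $f=\bar A_{H+mG}/\bar A_{mG}$. By Lemma \ref{transport}
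(i), $\nabla_{tG}\nabla_{t(G+H/m)}f=1$. Let $m\to\infty$. Since the vectors $tG$
are dense, $\nabla_h\nabla_hf=1$ for all $h\in\R^d$. Equivalently,
\begin{equation*}
f(X)f(Y)=f\big((X+Y)/2\big)^2\qquad\text{for a.e.\ }(X,Y).
\end{equation*}
Integrating in $Y$ against a test function $g$ with $\int fg\neq0$ shows that
$f$ is smooth. Its phase then has vanishing second derivatives, so that
$f(X)=c_H\e^{-i\omega(H)\cdot X}$. The map $\omega$ is additive, because
$G\mapsto\bar A_G(X)$ is a character. Thus $\omega(H)=MH$ for a real matrix $M$.
By Lemma \ref{transport} (i), $H\cdot MH=0$ for all $H\in\Lat^*$. So $M$ is
antisymmetric.
\end{proof}

To finish the proof of Lemma \ref{doubling}, take the rotations
$O_j:=\e^{-M/R_j}$. For $y\in B_{2R_j}$,
\begin{equation*}
\e^{-iO_jG\cdot y}=\e^{-iG\cdot y}\,\e^{iMG\cdot y/R_j}+\mathcal O(1/R_j).
\end{equation*}
By \eqref{vague} and Lemma \ref{affine}, $a_{2R_j}(\eta_j,O_jG)\to c_G$ for each
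$G\in\Lat^*$. Hence $\liminf_jI_{2R_j}(\eta_j)\geq1$. Also
$I_{2R_j}(\eta_j)\leq a_{2R_j}(\eta_j,0)\to1$, since $\bar A_0=1$.
\hfill$\square$

\section{Proof of Theorem \ref{rigidity}\label{proofrigid}}

Let $0<\varepsilon_1\leq10^{-9}$, to be fixed at the end. Let $\mathcal E$ be
the event that $I_R(\eta)\geq1-\varepsilon_1$ for all large $R$ of the form
$2^n$.

\begin{lemma}[Coherence is typical]\label{typical}
For large $J$, \eqref{hyp} implies $\nu(\mathcal E)\geq1-\varepsilon_1$.
\end{lemma}

\begin{proof}
Otherwise there are states $\nu_j$, for infinitely many $j$, which satisfy
\eqref{hyp} with $J=j$ and have $\nu_j(\mathcal E)<1-\varepsilon_1$. Let
$u_{s,j}$ be the spectral component of the t.i.\ random field $\varphi_s*\eta$
on the sphere $|k|=s$, with respect to $\nu_j$, and let $r_{s,j}$ be the
remainder. Almost surely $(\Delta+s^2)u_{s,j}=0$ in the sense of distributions.
If the support of $\hat\varphi_s$ lies in $\{1/j\leq|k|\leq j\}$, then
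$\nu_j(|r_{s,j}(0)|^2)\leq1/j$.

Among the radii with this property take the smallest ones, at most $\sqrt j$ in
number, and put
\begin{equation*}
g_j(x):=\delta(\eta-x)+\sum_s|r_{s,j}(x)|^2 .
\end{equation*}
Each fixed $s$ occurs in the sum for large $j$, and
$\nu_j(g_j(0))\leq2j^{-1/2}$. By Theorem \ref{ergodic},
$\nu_j(\mathcal Mg_j>j^{-1/4})\leq Cj^{-1/4}$. For large $j$ we can thus pick
$\eta_j\notin\mathcal E$ with $\mathcal Mg_j\leq j^{-1/4}$. This sequence is
regular, which contradicts Proposition \ref{coherence}.
\end{proof}

Let $\nu$ satisfy \eqref{hyp}. By Markov's inequality, ergodic components
$\hat\nu$ of total weight at least $1-J^{-1/2}$ satisfy
$\hat\nu(\delta)\leq J^{-1/2}$. By compactness of $E_1$, their densities are
within $\varepsilon_1\rho_*$ of $\rho_*$ when $J$ is large. Together with Lemma
\ref{typical}, components of total weight at least $1-2\varepsilon_1$ satisfy
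\begin{equation*}
\hat\nu(\mathcal E)>0\qquad\text{and}\qquad
|\rho(\hat\nu)/\rho_*-1|\leq\varepsilon_1 .
\end{equation*}
Fix such a component.

\emph{Bragg peaks.} By Theorem \ref{ergodic}, there is $\eta\in\mathcal E$ whose
averages over balls converge to the $\hat\nu$--mean for all continuous functions
on $\Conf$. We claim that, for any sequences $R_n\to\infty$ and $k_n\to k$,
\begin{equation}\label{WW}
\limsup_n|a_{R_n}(\eta,k_n)|^2\leq\rho_*^{-2}S_{\hat\nu}(\{k\}).
\end{equation}
Indeed, for fixed $L$, one has
$a_{R_n}(\eta,k_n)=\Av_{B_{R_n}}A_{k_n}^L(\eta;\cdot)+o(1)$. Moreover,
$|A_{k_n}^L(\eta;x)|=|A_k^L(\eta;x)|+o(1)$ uniformly in $x$, and
$|A_k^L(\eta;x)|^2$ is a continuous function of $\eta-x$. By the
Cauchy--Schwarz inequality, the left--hand side of \eqref{WW} is at most
\begin{equation*}
\rho_*^{-2}\int\hat\chi\big(L(k'-k)\big)^2\,\dd S_{\hat\nu}(k').
\end{equation*}
Letting $L\to\infty$ proves \eqref{WW}. The maximizers in $I_{2^n}(\eta)$
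converge along a subsequence to some $O\in\mathrm O(d)$. Therefore
\begin{equation*}
S_{\hat\nu}(\{OG_i\})\geq(1-\varepsilon_1)^2\rho_*^2,\qquad i=1,\dots,d .
\end{equation*}

\emph{The periodic state.} By the spectral theorem, $a_R(\eta,OG_i)$ converges
in $L^2(\hat\nu)$ to a function $\Psi_i$ with
$\hat\nu(|\Psi_i|^2)=\rho_*^{-2}S_{\hat\nu}(\{OG_i\})$ and
$\Psi_i(\eta+x)=\e^{-iOG_i\cdot x}\Psi_i(\eta)$. By ergodicity, $|\Psi_i|$ is a
constant, which is at least $1-\varepsilon_1$. Define $c(\eta)\in\R^d/O\Lat$ by
\begin{equation*}
\Psi_i(\eta)=|\Psi_i|\,\e^{-iOG_i\cdot c(\eta)},\qquad i=1,\dots,d .
\end{equation*}
Then $c(\eta+x)=c(\eta)+x$. Conditioning on $c$ writes $\hat\nu$ as the average,
over a unit cell, of the translates of an $O\Lat$--invariant measure $\pi$ under
which $c=0$.

Let $\mathcal V$ be the Voronoi cell of $0$ in $O\Lat$. Its volume is
$1/\rho_*$. By periodicity,
\begin{equation*}
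\pi\big(|\eta\cap\mathcal V|\big)=\frac{\rho(\hat\nu)}{\rho_*}
\in[1-\varepsilon_1,1+\varepsilon_1],\qquad
\pi\Big(\sum_{y\in\eta\cap\mathcal V}\e^{-iOG_i\cdot y}\Big)=|\Psi_i| .
\end{equation*}
On $\mathcal V$ one has $|y|^2\leq C\sum_i(1-\cos(OG_i\cdot y))$. Hence
\begin{equation*}
\pi\Big(\sum_{y\in\eta\cap\mathcal V}|y|^2\Big)\leq C\varepsilon_1 .
\end{equation*}
We may assume $\varepsilon<1/2$. Then $B_\varepsilon$ contains at most one
particle, and it contains one with probability at least
$1-\varepsilon_1-C\varepsilon_1/\varepsilon^2$. For sufficiently small
$\varepsilon_1$, the measure $\pi$ is an $\varepsilon$--crystal and
$2\varepsilon_1\leq\varepsilon$. This proves Theorem \ref{rigidity}.
\hfill$\square$

\chapter{Appendix\label{appendix}}

We collect the standard results used above, in the form in which they are
needed.

\begin{theorem}[Thermodynamic limit {\cite[Sections 3.4--3.5]{Ruelle}}]
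\label{ruelle}
Let a pair potential have a hard core, be bounded below, and be
$\mathcal O(r^{-d-1})$ at infinity. Then, for all $T>0$ and all chemical
potentials, the pressures $p_l$ of classical particles, bosons and fermions
converge as $l\to\infty$.
\end{theorem}

\begin{theorem}[Lagrange, Gauss; see \cite{ConwaySloane}]\label{gauss}
For $d\in\{2,3\}$, a lattice in $\R^d$ with minimal distance at least $\sqrt2$
has density at most $\rho_*$. Equality holds only if it is congruent to $\Lat$.
\end{theorem}

\begin{theorem}[Wiener's ergodic theorem \cite{Wiener}]\label{ergodic}
Let $g\geq0$ be an integrable t.i.\ random field on $\R^d$. For $t>0$, the
probability that $\mathcal Mg>t$ is at most $C_d\,t^{-1}\mathbb Eg(0)$. In the
ergodic case, $\Av_{B_R}g\to\mathbb Eg(0)$ almost surely.
\end{theorem}

\begin{theorem}[Young measures \cite{Ball}]\label{young}
Let $z_j$ be measurable maps from $\R^d$ to a compact metric space $\mathcal Z$.
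There are a subsequence and a measurable family $\{\mathbb P_X\}$ of probability
measures on $\mathcal Z$ such that, for every continuous $f$, the functions
$f\circ z_j$ converge to $X\mapsto\int f\,\dd\mathbb P_X$ in the
weak$^*$--topology of $L^\infty(\R^d)$.
\end{theorem}

\begin{theorem}[Wiener's lemma; see \cite{Rudin}]\label{wiener}
For a finite positive measure $\alpha$ on $\mathbb T$,
\begin{equation*}
\lim_{n\to\infty}\frac1{|F_n|}\sum_{G\in F_n}|\hat\alpha(G)|^2
=\sum_{a\in\mathbb T}\alpha(\{a\})^2 .
\end{equation*}
\end{theorem}

\backmatter
\chapter*{Index of Notation}

\noindent\textbf{Configurations and states}\smallskip

\noindent $\Conf$, $E_1$, $\rho(\nu)$ and $S_\nu$ are defined in Section
\ref{states}.

\noindent $\Lat$, $\Lat^*$, $\rho_*$, $K$, $\mathcal S$, $\X$ and $\delta$ are
given by Definition \ref{lattice}.

\noindent $\mathit\Omega[V]$ and $\mathit\Omega_{v,\mu}$ are sets of limit Gibbs
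states, see Definition \ref{limit}.\medskip

\noindent\textbf{Interactions and pressures}\smallskip

\noindent $w_R$, $Q_R$ and $Q_\infty$ are given by Definition \ref{QR}.

\noindent $\Phi_j$, $e_j$ and $\gamma_j$ are defined in Section \ref{short}.

\noindent $\Pre(W)$ and $\Pi(W,t)$ are the pressures of Chapter
\ref{construction}.\medskip

\noindent\textbf{Amplitudes}\smallskip

\noindent $a_R$, $I_R$, $A_G^L$, $A_G$ and $\bar A_G$ are defined in Chapter
\ref{bragg}.

\end{document}
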